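\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Hg{\mathcal H_g}
\def\Mg{\mathcal M_g}
\def\T{\mathcal T}
\def\MM{\mathbb M}
\def\Mb{\overline{\mathbb M}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title[High-dimensional homology of mapping class groups]{High-dimensional homology groups of the mapping class groups of a handlebody and a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class groups of a genus $g$ handlebody and of its boundary surface both have virtual cohomological dimension $4g-5$. We prove that, for each fixed $k$, their rational homology in degree $4g-5-k$ grows at most exponentially in $g$, also with twisted coefficients. Hence the growth in degree $4g-6$ is exactly exponential. We also prove that the rational homology of the handlebody group vanishes in degree $4g-5$.
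\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge2$ and a handlebody $H_g$ of genus $g$, and put $\Sigma_g=\partial H_g$. We write $\Mg$ for the mapping class group of $\Sigma_g$, and $\Hg\subset\Mg$ for that of $H_g$. The variants of $\Hg$ in which a point or a 2-disk of $\Sigma_g$ is kept fixed are written $\Hg^*$ and $\mathcal H_{g,1}$. All modules in this paper are vector spaces over $\Q$. By Harer~\cite{Harer} and Hirose~\cite{Hirose}, both $\Mg$ and $\Hg$ have virtual cohomological dimension $4g-5$. We call $k$ the \emph{codimension} of the degree $4g-5-k$.

The total Betti number of $\Mg$ grows faster than any exponential function of $g$, by Harer--Zagier~\cite{HZ}. In codimension $0$, Broaddus~\cite{Broaddus} showed that the dualizing module of $\Mg$ is cyclic, and Church--Farb--Putman~\cite{CFP} and Morita--Sakasai--Suzuki~\cite{MSS} proved that
\begin{equation}\label{eq:CFP}
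H_{4g-5}(\Mg;\Q)=0.
\end{equation}
Chan--Galatius--Payne~\cite{CGP} discovered that the homology in codimension $1$ grows at least exponentially. Payne--Willwacher~\cite{PW2,PW11} found exponential lower bounds in many other codimensions. These results treat one weight of the mixed Hodge structure at a time. They leave open whether the full homology in a fixed codimension grows exponentially, or super-exponentially like the total homology.

For $\Hg$, Ishida--Sato~\cite{IS} computed the first homology with coefficients in $H_1(\Sigma_g)$, and Hatcher--Wahl~\cite{HW} proved homological stability. Near the top degree, Hainaut--Petersen~\cite{HP} showed that the classes of \cite{CGP} come from $\Hg$, and Borinsky--Br\"uck--Willwacher~\cite{BBW} computed the next weight. Petersen--Wade~\cite{PWade} proved that $\Hg$ is a virtual duality group. Andrew--Hensel--Hughes--Wade~\cite[Section~5]{AHHW} ask for generators of its dualizing module, whether this module is cyclic, and whether the analogue of \eqref{eq:CFP} holds.

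We prove the following two theorems.

\begin{theorem}\label{thm:growth}
Let $g\ge2$ and $k\ge0$.
\begin{enumerate}
\item For every finite-dimensional $\Mg$-module $M$,
\[
\dim H_{4g-5-k}(\Mg;M)\le (2g+k+2)^{k(k+2)}\,(k+1)^{2g+k+2}\dim M.
\]
\item There is a constant $C_k$, depending only on $k$, such that for every finite-dimensional $\Hg$-module $M$,
\[
\dim H_{4g-5-k}(\Hg;M)\le C_k^{\,g}\dim M.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:vanish}
For every $g\ge2$, we have $H_{4g-5}(\Hg;\Q)=0$.
\end{theorem}

As far as we know, no exponential upper bound was available for either group in any positive codimension. By Theorem~\ref{thm:growth}, the growth is exactly exponential in every codimension where an exponential lower bound holds. Theorem~\ref{thm:vanish} answers the third question from \cite{AHHW} above, and Proposition~\ref{prop:gens} answers the first over $\Q$. We do not decide the second.

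Both theorems come from a Lefschetz type theorem: homology of codimension $k$ is detected on Riemann surfaces that carry a function of degree at most $k+2$ with a single pole (Theorem~\ref{thm:lefschetz}). Several ingredients are borrowed. Filtering moduli space by the order of a pole is due to Arbarello~\cite{Arbarello}, and spaces of functions were used in a related way by Diaz~\cite{Diaz} and Looijenga~\cite{Looijenga}. The cells of Section~\ref{sec:cells} are those of Bianchi's Hurwitz spaces~\cite{BianchiM}. Proposition~\ref{prop:stratum} is a form of the Koszul property of symmetric groups studied by Visy~\cite{Visy} and Bianchi~\cite{BianchiP}. Cell counts were used to bound Betti numbers of Hurwitz spaces in \cite{EVW}. The new step is to put the functions of all degrees into one sphere bundle over Teichm\"uller space, and to filter it by the degree and by the position of the critical values at once.

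The paper is arranged as follows.

In Section~\ref{sec:cor}, we give corollaries on growth rates and on $\Hg^*$ and $\mathcal H_{g,1}$.

In Section~\ref{sec:space}, we construct the sphere bundle and show that each of its strata has cohomology in a single degree.

In Section~\ref{sec:surface}, we prove the Lefschetz type theorem and Theorem~\ref{thm:growth}~(1).

In Section~\ref{sec:handle}, we prove Theorem~\ref{thm:growth}~(2) by counting the handlebodies to which a cell can degenerate.

In Section~\ref{sec:vanish}, we prove Theorem~\ref{thm:vanish} by showing that the top homology of $\Hg$ has only one weight.

\section{On growth rates and the groups fixing a point or a 2-disk}\label{sec:cor}

Let $G_g$ be $\Mg$ or $\Hg$. It is shown in \cite{CGP} and \cite{HP} that $\dim H_{4g-6}(G_g;\Q)\ge1.32^g$ for all large $g$. Theorem~\ref{thm:growth} therefore gives:

\begin{cor}
For all sufficiently large $g$,
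\[
1.32^g\le\dim H_{4g-6}(\Hg;\Q)\le C_1^{\,g},
\]
and
\[
1.32\le\liminf_{g\to\infty}\bigl(\dim H_{4g-6}(\Mg;\Q)\bigr)^{1/g}
\le\limsup_{g\to\infty}\bigl(\dim H_{4g-6}(\Mg;\Q)\bigr)^{1/g}\le4.
\]
\end{cor}

\begin{cor}
For $g\ge2$,
\[
H_{4g-3}(\Hg^*;\Q)=H_{4g-2}(\mathcal H_{g,1};\Q)=0.
\]
For fixed $k$, the dimensions of $H_{4g-3-k}(\Hg^*;\Q)$ and $H_{4g-2-k}(\mathcal H_{g,1};\Q)$ grow at most exponentially in $g$.
\end{cor}

\begin{proof}
The kernels of the forgetful maps onto $\Hg$ are the fundamental groups of $\Sigma_g$ and of its unit tangent bundle. These are closed oriented aspherical manifolds of dimension $d=2$ and $d=3$, with Betti numbers at most $2g$. In total degree $4g-5+d-k$, the Lyndon--Hochschild--Serre spectral sequence has at most four nonzero $E^2$ terms. Each is a twisted homology group of $\Hg$ of codimension at most $k$, so Theorem~\ref{thm:growth} applies. When $k=0$, the only term is $H_{4g-5}(\Hg;\Q)$, which is zero by Theorem~\ref{thm:vanish}.
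\end{proof}

\section{A space of meromorphic functions}\label{sec:space}

In this section, $G$ is any subgroup of $\Mg$ and $M$ is any $G$-module. Suppose that $G$ acts properly on a locally compact space $Y$. We write $H^j_{G,c}(Y)$ for the compactly supported cohomology of $Y/G$ with coefficients in the sheaf of equivariant locally constant $M$-valued functions. It is contravariant for proper equivariant maps and covariant for open inclusions. A closed invariant subset and its complement give the usual long exact sequence.

Teichm\"uller space $\T$ of $\Sigma_g$ is a contractible oriented manifold of dimension $6g-6$. Since finite stabilizers have no rational homology, Poincar\'e duality gives a natural isomorphism
\begin{equation}\label{eq:PD}
H_{4g-5-k}(G;M)\cong H^{2g-1+k}_{G,c}(\T).
\end{equation}

\subsection{The sphere bundle and its filtration}
Let $\mathcal C\to\T$ be the universal curve. Its points are pairs $(C,p)$ of a marked Riemann surface and a point on it. By Riemann--Roch, the spaces $H^0(C,\mathcal O(4g\cdot p))/\C$ form an $\Mg$-equivariant complex vector bundle of rank $3g$ over $\mathcal C$. Let $X$ be its sphere bundle, and let $\pi\colon X\to\T$ be the projection, which is proper.

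A point of $X$ is thus a triple $(C,p,f)$. Here $f$ is a nonconstant meromorphic function whose only pole is $p$, of order at most $4g$. It is taken up to the substitutions $f\mapsto af+b$ with $a>0$ and $b\in\C$.

\begin{lemma}\label{lem:pullback}
The map $\pi^*\colon H^j_{G,c}(\T)\to H^j_{G,c}(X)$ is injective for all $j$.
\end{lemma}

\begin{proof}
Pull back to $\mathcal C$, multiply by the vertical Euler class and integrate along the fiber. This is multiplication by $2-2g$, so the pullback to $\mathcal C$ is injective (compare \cite[Proposition~3.1]{Morita}). By the Gysin sequence, the pullback from $\mathcal C$ to $X$ is injective for $j<6g$. For larger $j$ we have $H^j_{G,c}(\T)=0$.
\end{proof}

Let $e=e(f)\ge2$ be the order of the pole of $f$. The form $df$ has
\[
n=2g+e-1
\]
zeros, counted with multiplicity. By a critical value we always mean a finite one. A \emph{column} of $f$ is a vertical line in $\C$ that contains a critical value. Let $c=c(f)\ge1$ be the number of columns. Let $X_{e,c}\subset X$ be the set where the two invariants take the values $e$ and $c$, and put
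\[
X^k=\bigcup_{e+c\le k+3}X_{e,c}.
\]
Note that $X^{-1}$ is empty and that $X^k=X$ for large $k$.

\begin{lemma}\label{lem:closed}
The set $X^k$ is closed in $X$. Each $X_{e,c}$ with $e+c=k+3$ is open and closed in $X^k\setminus X^{k-1}$.
\end{lemma}

\begin{proof}
It is enough to show that $e$ and $c$ are lower semicontinuous. This is clear for $e$. Suppose $(C_i,p_i,f_i)\to(C,p,f)$, and choose representatives with $f_i\to f$ locally uniformly away from $p$. By Hurwitz's theorem, every zero of $df$ is a limit of zeros of $df_i$. So every column of $f$ is a limit of columns of $f_i$, and $c(f_i)\ge c(f)$ for large $i$.
\end{proof}

\subsection{Cells}\label{sec:cells}
Fix $e$ and $c$. Over a half-plane lying below all critical values, $f$ is a trivial covering with $e$ sheets. Let $\widetilde X_{e,c}\to X_{e,c}$ be the $e$-fold covering obtained by choosing one of these sheets.

The group $\Mg$ acts freely on $\widetilde X_{e,c}$. Indeed, if $h$ is an automorphism of $C$ with $f\circ h=af+b$ and $a>0$, then $f\circ h=f$ because $h$ has finite order. If $h$ also fixes a sheet, it is the identity. Put $B_{e,c}=\widetilde X_{e,c}/\Mg$.

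Join each critical value to the lower half-plane by a path running down just to the right of its column. Monodromy along the corresponding loops attaches a nontrivial permutation to each critical value. We list these permutations column by column, in the order in which the paths leave the half-plane. Then the product of consecutive entries is the monodromy around the corresponding critical values. The product of all entries is an $e$-cycle. The chosen sheet determines a numbering of the sheets for which this product is $(1\,2\,\cdots\,e)$.

For $\sigma$ in the symmetric group $S_e$, let $|\sigma|$ be $e$ minus the number of cycles of $\sigma$. This is the least number of transpositions with product $\sigma$. An \emph{array} is a list of $c$ nonempty sequences of nontrivial elements of $S_e$, whose total product is $(1\,2\,\cdots\,e)$ and whose lengths $|\sigma|$ add up to $n$.

By Riemann's existence theorem and the Riemann--Hurwitz formula, a point of $B_{e,c}$ is the same as an array together with a configuration of points of the corresponding shape on $c$ vertical lines. The configuration is taken up to translation and positive scaling. The topology of $B_{e,c}$ is described by the following standard lemma; see also \cite{BianchiM}.

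\begin{lemma}\label{lem:local}
A neighborhood basis of a point of $B_{e,c}$ is obtained as follows. Move the columns slightly. Replace each critical value, with monodromy $\sigma$, by one or several nearby consecutive values in its column, whose monodromies satisfy
\[
\sigma=\sigma_1\cdots\sigma_l,\qquad|\sigma|=|\sigma_1|+\cdots+|\sigma_l|.
\]
\end{lemma}

\begin{proof}
Choose disjoint small disks $\Delta$ around the critical values of $f$. Each component of $f^{-1}(\Delta)$ is a disk on which $f$ has the form $w\mapsto w^r$. A nearby function with a pole of the same order is uniformly close to $f$ as a map to $\mathbb P^1$. It is therefore obtained by replacing each of these disks by another branched cover of $\Delta$ by a disk of the same degree.

Conversely, such a cover is the restriction of a polynomial $w^r+a_2w^{r-2}+\cdots+a_r$. If its critical values are small, then so are its coefficients. The replacement gives a continuous family of triples $(C,p,f)$ over the space of small coefficients. Hence these replacements form a neighborhood basis.

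Finally, a cover of $\Delta$ with monodromies $\sigma_1,\dots,\sigma_l$ and boundary monodromy $\sigma$ has Euler characteristic $e-\sum|\sigma_i|$ and has $e-|\sigma|$ boundary circles. So it is a union of disks exactly when $|\sigma|=\sum|\sigma_i|$.
\end{proof}

There are always at least two critical values, since $g>0$. Hence the points with a given array of $m$ entries form an open cell of dimension $m+c-3$. The images in $X_{e,c}$ of the lifts of these cells are again open cells, and we call them the cells of $X$. The largest dimension occurs when all entries are transpositions. It is
\[
n+c-3=2g-1+k,\qquad\text{where }k=e+c-3.
\]
We call such a cell a \emph{top cell} of $X_{e,c}$. In particular $X^k$ has dimension at most $2g-1+k$.

\subsection{The cohomology of a stratum}
The \emph{height} of a transposition $(a\,b)$ with $a<b$ is $b$. A word in transpositions is \emph{reduced} if its length equals $|\sigma|$, where $\sigma$ is its product. It is \emph{normal} if its heights strictly increase.

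\begin{lemma}\label{lem:normal}
Every permutation is the product of exactly one normal word, and this word is reduced. Any other reduced word with the same product has a lexicographically larger sequence of heights.
\end{lemma}

\begin{proof}
Let $t,t'$ be consecutive letters of a reduced word, so that $t\ne t'$. If $t$ is higher than $t'$, replace $(t,t')$ by $(t',t'tt')$. This exchanges the two heights. If $t=(a\,b)$ and $t'=(a'\,b)$ both have height $b$, replace $(t,t')$ by $(tt't,t)$, where $tt't=(a\,a')$ has height less than $b$.

Both moves preserve the length and the product, and lower the sequence of heights lexicographically. They stop only at a normal word. So every permutation is the product of a reduced normal word. Since there are exactly $\prod_{b=2}^{e}b=e!$ normal words, the lemma follows.
\end{proof}

Let $W$ be an array of transpositions. An \emph{ascent} of $W$ is a pair of consecutive entries in one column whose heights strictly increase. Let $a_{e,c}$ be the number of arrays of transpositions with no ascent.

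\begin{prop}\label{prop:stratum}
Let $k=e+c-3$. Then $H^j_{G,c}(X_{e,c})=0$ for $j\ne2g-1+k$. If $G=\Mg$ and $M$ is finite-dimensional, then
\[
\dim H^{2g-1+k}_{G,c}(X_{e,c})\le a_{e,c}\dim M.
\]
\end{prop}

\begin{proof}
By transfer, $H^j_{G,c}(X_{e,c})$ is a direct summand of $H^j_{G,c}(\widetilde X_{e,c})$. So we may work with $\widetilde X_{e,c}/G$, which is a covering space of $B_{e,c}$.

To each array we assign an array of transpositions, by replacing every entry with its normal word. Let $Z_W\subset B_{e,c}$ be the union of the cells to which $W$ is assigned. These cells are obtained from $W$ by multiplying out across an arbitrary set of ascents, by Lemma~\ref{lem:normal}.

Use as coordinates the positions of the columns, the position of the first point in each column, and the gaps between consecutive points. By Lemma~\ref{lem:local}, $Z_W$ is the set where the gaps at ascents are nonnegative and the other gaps are positive, modulo translation and scaling. We can normalize the scaling by a coordinate that is always positive. If $c\ge2$, take the distance between two columns. If $c=1$, take a gap that is not an ascent, which exists because $n>e-1$. Thus, if $W$ has $s$ ascents,
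\[
Z_W\cong\R^{2g-1+k-s}\times[0,\infty)^{s}.
\]
This space is contractible. Its compactly supported cohomology is zero if $s>0$. If $s=0$, it is one copy of the coefficients, in degree $2g-1+k$.

Let $h(W)$ be the sequence of all $n$ heights in $W$. By Lemma~\ref{lem:local}, passing to the closure of a cell multiplies runs of consecutive entries whose lengths add. The normal words of such a run concatenate to a reduced word. By Lemma~\ref{lem:normal}, the closure of $Z_W$ therefore lies in the union of $Z_W$ and the sets $Z_{W'}$ with $h(W')<h(W)$ lexicographically.

Ordering the arrays $W$ compatibly with $h$, we obtain a finite filtration of $B_{e,c}$ by closed sets whose successive differences are the $Z_W$. Our covering and its coefficient system are trivial over each $Z_W$. Both claims now follow from the long exact sequences.
\end{proof}

\section{Proof of Theorem~\ref{thm:growth} for $\Mg$}\label{sec:surface}

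\begin{theorem}\label{thm:lefschetz}
For every subgroup $G\subset\Mg$, every $G$-module $M$ and every $k\ge-1$, the pullback
\[
H^j_{G,c}(\T)\longrightarrow H^j_{G,c}(X^k)
\]
is injective for $j\le2g-1+k$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:closed} and Proposition~\ref{prop:stratum}, $H^*_{G,c}(X^l\setminus X^{l-1})$ is concentrated in degree $2g-1+l$. Hence $H^j_{G,c}(X\setminus X^k)=0$ for $j\le2g-1+k$. In this range the restriction from $X$ to $X^k$ is injective. Combine this with Lemma~\ref{lem:pullback}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth} (1)]
Take $G=\Mg$ and $j=2g-1+k$. Since $H^j_{G,c}(X^{k-1})=0$, the group $H^j_{G,c}(X^k)$ is a quotient of $H^j_{G,c}(X^k\setminus X^{k-1})$. By \eqref{eq:PD}, Theorem~\ref{thm:lefschetz} and Proposition~\ref{prop:stratum},
\begin{equation}\label{eq:bound}
\dim H_{4g-5-k}(\Mg;M)\le\dim M\sum_{e+c=k+3}a_{e,c}.
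\end{equation}
In an array with no ascent, the heights in each column weakly decrease. They are therefore determined by the number of times each height occurs in each column. These are $c(e-1)$ nonnegative integers with sum $n$. Given the heights, each entry can be chosen in at most $e-1$ ways. Thus
\[
a_{e,c}\le(n+1)^{c(e-1)-1}(e-1)^n.
\]
The sum in \eqref{eq:bound} has at most $k+1$ terms. In each of them $c\le k+1$, $e-1\le k+1$ and $n\le2g+k+1$. This gives the stated bound.
\end{proof}

\begin{remark}
For $k=-1$ and $k=0$ we recover rational forms of Harer's upper bound and of Broaddus's theorem. For $k=1$ we have $a_{2,2}=2g$ and $a_{3,1}<2^{2g+3}$, so that
\[
\dim H_{4g-6}(\Mg;M)\le9\cdot4^g\dim M.
\]
By Shapiro's lemma, both parts of Theorem~\ref{thm:growth} extend to subgroups of finite index, with the bound multiplied by the index.
\end{remark}

\begin{remark}
Let $\mathcal W_d\subset\T$ be Arbarello's locus of surfaces having a function of degree at most $d$ with a single pole. It contains $\pi(X^{d-2})$. So the restriction $H^j_{G,c}(\T)\to H^j_{G,c}(\mathcal W_d)$ is injective for $j\le2g+d-3$. This is the conclusion one would obtain if the strata of Arbarello's flag were affine, although in general they are not~\cite{AM}.
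\end{remark}

\section{Proof of Theorem~\ref{thm:growth} for $\Hg$}\label{sec:handle}

From now on $G=\Hg$. By a \emph{handlebody} $V$ we mean a translate of the filling $H_g$ of $\Sigma_g$ by a mapping class, that is, an element of $\Mg/\Hg$. Call a multicurve \emph{simple} if it cuts the surface into planar pieces. A simple multicurve consists of meridians of exactly one handlebody. Any curve disjoint from it is also a meridian of that handlebody.

For $0<\varepsilon<\log(3+\sqrt8)$, let $U_\varepsilon(V)\subset\T$ be the set of surfaces on which the simple closed geodesics shorter than $\varepsilon$ form a simple multicurve of meridians of $V$. These open sets are disjoint for distinct $V$. Put $U=U_\varepsilon(H_g)$. We use the following theorem.

\begin{theorem}[Hainaut--Petersen \cite{HP}; see also {\cite[Section~3]{PWade}}]
The $\Hg$-invariant open set $U$ is contractible.
\end{theorem}

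By Poincar\'e duality, extension by zero is therefore an isomorphism
\begin{equation}\label{eq:horo}
H^j_{G,c}(U)\cong H^j_{G,c}(\T).
\end{equation}

Let $(C,p,f)\in X$, and let $P$ be the set of critical values of $f$. We give $\C\setminus P$ its complete hyperbolic metric. The next lemma adapts an argument of Douady--Hubbard~\cite{DH}.

\begin{lemma}\label{lem:short}
There is $\eta>0$, and for each $g$ there is $\varepsilon_0>0$, with the following properties. Let $\Gamma$ be the set of simple closed geodesics of $\C\setminus P$ shorter than $\eta$.
\begin{enumerate}
\item The multicurve $\Gamma$ is isotopic to a family of at most $n$ disjoint round circles.
\item If $\varepsilon<\varepsilon_0$ and $C\in U_\varepsilon(V)$, then $f^{-1}(\Gamma)$ is a simple multicurve of meridians of $V$, possibly with trivial or parallel components.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\eta$ is small, the curves of $\Gamma$ have disjoint collars of large modulus. An annulus of large modulus in $\C$ contains an essential round annulus~\cite[Theorem~2.1]{McMullen}. There are at most $n$ curves because $|P|\le n$.

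(2) A geodesic $\gamma\subset C$ shorter than $\varepsilon$ has a collar whose modulus tends to infinity as $\varepsilon\to0$. The number of points of $Q=f^{-1}(P\cup\{\infty\})$ is bounded in terms of $g$. So some essential subannulus of the collar misses $Q$ and still has large modulus. For small $\varepsilon$, it follows that $\gamma$ is isotopic in $C$ to a simple closed geodesic $\gamma'$ of $C\setminus Q$ shorter than $\eta$.

The map $f\colon C\setminus Q\to\C\setminus P$ is a local isometry, and a sufficiently short closed geodesic is a multiple of a simple one. Hence $\gamma'$ is a component of $f^{-1}(\Gamma)$. Thus $f^{-1}(\Gamma)$ contains, up to isotopy, a simple multicurve of meridians of $V$. This proves (2).
\end{proof}

We fix such an $\eta$, and assume $\varepsilon<\varepsilon_0$ from now on.

\begin{lemma}\label{lem:count}
A top cell of $X_{e,c}$ meets $\pi^{-1}(U_\varepsilon(V))$ for at most $2^{12nc}$ handlebodies $V$.
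\end{lemma}

\begin{proof}
Trivialize the family of pairs $(\C,P)$ over the cell by homeomorphisms that preserve the columns. This trivialization lifts to the marked surfaces. By Lemma~\ref{lem:short}~(2), the handlebody $V$ is determined by the isotopy class of $\Gamma$ in this fixed punctured plane.

By Lemma~\ref{lem:short}~(1), we may take $\Gamma$ transverse to the columns, meeting each of them in at most $2n$ points. The columns cut the plane into $c+1$ regions, and no component of $\Gamma$ lies inside one region. So the isotopy class of $\Gamma$ is determined by two kinds of data.
\begin{itemize}
\item For each column, the order in which points of $P$ and points of $\Gamma$ occur on it. This is a binary word of length at most $3n$, so there are at most $2^{4n}$ choices.
\item For each region, a non-crossing matching of at most $4n$ boundary points. There are at most $2^{4n}$ choices.
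\end{itemize}
The total is at most $2^{4n(2c+1)}\le2^{12nc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth} (2)]
Put $j=2g-1+k$ and $Y=X^k\cap\pi^{-1}(U)$. By \eqref{eq:PD}, \eqref{eq:horo} and Theorem~\ref{thm:lefschetz}, the composition
\[
H_{4g-5-k}(\Hg;M)\cong H^j_{G,c}(U)\longrightarrow H^j_{G,c}(Y)\longrightarrow H^j_{G,c}(X^k)
\]
is injective.

Let $O$ be the union of the $j$-dimensional cells of $X^k$ that meet $Y$. It is open in $X^k$. The set $Y\setminus O$ is a finite union of locally closed manifolds of dimension less than $j$. Hence $H^j_{G,c}(Y\cap O)\to H^j_{G,c}(Y)$ is onto. It follows that the image of the composition above lies in the image of $H^j_{G,c}(O)$. The dimension of this last group is at most $\dim M$ times the number of $\Hg$-orbits of cells in $O$.

The cells of $O$ are top cells of strata $X_{e,c}$ with $e+c=k+3$. The number of $\Mg$-orbits of top cells of $X_{e,c}$ is at most the number of arrays of transpositions, which is at most $2^n\binom e2^n\le e^{2n}$. For a top cell $\beta$ and $\varphi\in\Mg$, the cell $\varphi\beta$ meets $\pi^{-1}(U)$ exactly when $\beta$ meets $\pi^{-1}(U_\varepsilon(\varphi^{-1}H_g))$. By Lemma~\ref{lem:count}, this happens for at most $2^{12nc}$ cosets $\Hg\varphi$. Therefore
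\[
\dim H_{4g-5-k}(\Hg;M)\le(k+1)\bigl((k+2)^2\,2^{12(k+1)}\bigr)^{2g+k+1}\dim M,
\]
and the right side is at most $C_k^{\,g}\dim M$ for a suitable $C_k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:vanish}}\label{sec:vanish}

Let $\MM_g=\T/\Mg$ be the moduli space of curves, and let $\MM_{0,2g+2}$ be the moduli space of $2g+2$ labeled points on $\mathbb P^1$. Denote their Deligne--Mumford compactifications by $\Mb_g$ and $\Mb_{0,2g+2}$. Taking the double cover branched at the marked points defines a morphism
\[
\rho\colon\Mb_{0,2g+2}\longrightarrow\Mb_g
\]
with $\rho^{-1}(\MM_g)=\MM_{0,2g+2}$.

\subsection{Hyperelliptic cells}
Let $\alpha\subset\MM_{0,2g+2}$ be the set of configurations lying on a round circle in the order of their labels. It is a closed subset, homeomorphic to $\R^{2g-1}$.

The space $X^0=X_{2,1}$ has only one array. It is a disjoint union of open cells, permuted transitively by $\Mg$. The critical values together with $\infty$ identify each cell with $\alpha$, and on each cell $\pi$ is a lift of $\rho|_\alpha$. Fix one such lift $\tilde\rho\colon\alpha\to\T$.

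Consider a stable tree with $2g+2$ labeled legs. Call an edge or a leg \emph{odd} if it divides the labels into two sets of odd size. Every vertex has an even number of odd half-edges. If this number is $2r>0$, the corresponding piece of the double cover has genus $r-1$. If it is zero, there are two pieces of genus zero.

Call the tree \emph{rational} if every vertex has at most two odd half-edges, that is, if all pieces have genus zero. In a rational tree, the odd edges and legs form vertex-disjoint paths. These paths define a perfect matching $\mu$ of the labels. Inserting an edge into a rational tree gives a rational tree with the same matching.

For $a\in\Mb_{0,2g+2}$, let $\tau(a)$ be the tree dual to the nodes and to the simple closed geodesics shorter than $\eta$. Let $N_\mu$ be the set of those $a$ for which $\tau(a)$ is rational with matching $\mu$. Near a given point, $\tau$ can only gain edges. So the $N_\mu$ are disjoint open sets.

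Suppose that $\mu$ is non-crossing for the cyclic order of the labels. For $a\in\alpha$, join the matched points by geodesics in hyperbolic 3-space. These geodesics are disjoint and lie in one plane. The double cover of the closed ball branched along them is a handlebody. Through the marking $\tilde\rho$, it defines a handlebody $V_\mu$ that does not depend on $a$.

\begin{lemma}\label{lem:matching}
Let $a\in\alpha$, and suppose that $\tilde\rho(a)\in U_\varepsilon(V)$. Then $a\in N_\mu$ for a non-crossing matching $\mu$, and $V=V_\mu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:short}~(2), the tree $\tau(a)$ is rational. Let $\mu$ be its matching. By Lemma~\ref{lem:short}~(1), its edges are represented by round circles. So each edge divides the labels into two cyclic intervals. Any two of the paths defining $\mu$ are separated by an edge, and hence $\mu$ is non-crossing.

Each edge lies on at most one of these paths. So the hyperbolic plane bounded by its circle meets at most one of the branching geodesics, and at most once. The preimage of this plane in $V_\mu$ is then one disk or two disks. Thus the preimage of the circles is a simple multicurve of meridians of both $V$ and $V_\mu$, and $V=V_\mu$.
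\end{proof}

For each non-crossing $\mu$, choose $\varphi_\mu\in\Mg$ with $\varphi_\mu V_\mu=H_g$. Let $\beta_\mu$ be the cell of $X^0$ given by $\varphi_\mu\tilde\rho$. By Lemma~\ref{lem:matching}, every cell of $X^0$ that meets $\pi^{-1}(U)$ is an $\Hg$-translate of some $\beta_\mu$. Theorem~\ref{thm:lefschetz} with $k=0$ now shows that, for every $\Hg$-module $M$, the natural map
\begin{equation}\label{eq:eval}
H_{4g-5}(\Hg;M)\cong H^{2g-1}_{G,c}(U)\longrightarrow\bigoplus_\mu M,\qquad
u\longmapsto\Bigl(\int_{\beta_\mu}u\Bigr)_\mu,
\end{equation}
is injective.

\begin{prop}\label{prop:gens}
The rational dualizing module $D=H^{4g-5}(\Hg;\Q[\Hg])$ is generated by the classes of the cells $\beta_\mu$, where $\mu$ runs over the non-crossing perfect matchings of $2g+2$ points on a circle.
\end{prop}

\begin{proof}
Rational Bieri--Eckmann duality~\cite{PWade} gives a natural isomorphism $H_{4g-5}(\Hg;M)\cong\Hom_{\Hg}(D,M)$. By Yoneda's lemma, integration over $\beta_\mu$ is evaluation at an element of $D$. This element is what we call the class of $\beta_\mu$. Let $M$ be the quotient of $D$ by the submodule these classes generate. The projection $D\to M$ lies in the kernel of \eqref{eq:eval}, so $M=0$.
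\end{proof}

\subsection{Weights}
Now let $M=\Q$. Let $Z\subset\Mb_g$ be the closed set of curves all of whose components have geometric genus zero. Let $\mathcal F$ be the extension by zero of the constant sheaf $\Q$ on $\MM_g$, and put
\[
K^j=H^j_Z(\Mb_g;\mathcal F).
\]
This is the cohomology of $\Mb_g$ relative to two subvarieties, namely the boundary and the complement of $Z$. Such groups carry functorial mixed Hodge structures~\cite{Deligne,Saito}. The next lemma is close to the discussion in \cite[Section~1.3]{HP}.

\begin{lemma}\label{lem:weight}
\begin{enumerate}
\item There is a natural isomorphism $K^j\cong H^j_c(U/\Hg;\Q)$.
\item The weight zero part $W_0K^{2g-1}$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N(\varepsilon)\subset\Mb_g$ be the open set of curves that are cut into planar pieces by the nodes and the geodesics shorter than $\varepsilon$. By compactness, these sets form a neighborhood basis of $Z$. We have $N(\varepsilon)\cap\MM_g=U/\Hg$, so
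\[
H^j_c(N(\varepsilon);\mathcal F)=H^j_c(U/\Hg;\Q).
\]
By \eqref{eq:horo}, the maps between these groups for different $\varepsilon$ are isomorphisms.

Triangulate $\Mb_g$ with $Z$ and the boundary as subcomplexes. The open regular neighborhoods $N'$ of $Z$ form a second neighborhood basis, and $K^j\to H^j_c(N';\mathcal F)$ is an isomorphism for each of them. Comparing the two inverse systems proves (1).

(2) For a stable graph $\Lambda$ of genus $g$, let $\Mb_\Lambda=\prod_v\Mb_{g_v,n_v}$, and let $Z_\Lambda\subset\Mb_\Lambda$ be the preimage of $Z$. The standard resolution of $\mathcal F$ by boundary strata gives a spectral sequence of mixed Hodge structures
\[
E_1^{p,q}=\bigoplus_{|E(\Lambda)|=p}\bigl(H^q_{Z_\Lambda}(\Mb_\Lambda;\Q)\otimes\det E(\Lambda)\bigr)^{\operatorname{Aut}\Lambda}\Longrightarrow K^{p+q},
\]
where $E(\Lambda)$ is the set of edges. Since $\Mb_\Lambda$ is a smooth compact connected orbifold, $H^q_{Z_\Lambda}(\Mb_\Lambda;\Q)$ has weights at least $q$. So only $q=0$ contributes to $W_0$. The group for $q=0$ is $\Q$ if all vertices of $\Lambda$ have genus zero, and is zero otherwise.

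Thus $W_0K^*$ is the cohomology of the complex of stable graphs with all vertices of genus zero. By a theorem of Chan--Galatius--Payne (\cite{CGP,CGP2}; see \cite[Theorem~1.1]{HP}), this cohomology is $W_0H^*_c(\MM_g;\Q)$. Finally, $H^{2g-1}_c(\MM_g;\Q)=0$ by \eqref{eq:CFP} and \eqref{eq:PD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
By \eqref{eq:PD}, \eqref{eq:horo} and Lemma~\ref{lem:weight}, it is enough to show that $K^{2g-1}$ is pure of weight zero.

The set $\rho^{-1}(Z)$ consists of the curves whose dual tree is rational. It is the disjoint union of closed subvarieties $Z_\mu\subset N_\mu$, one for each perfect matching $\mu$ of the labels. Let $\mathcal F_0$ be the extension by zero of $\Q$ on $\MM_{0,2g+2}$. Pulling back, and then forgetting the support of each summand, gives a morphism of mixed Hodge structures
\[
\Phi\colon K^{2g-1}\longrightarrow\bigoplus_\mu H^{2g-1}_{Z_\mu}(\Mb_{0,2g+2};\mathcal F_0)\longrightarrow\bigoplus_\mu H^{2g-1}_c(\MM_{0,2g+2};\Q).
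\]
The variety $\MM_{0,2g+2}$ is the complement of a hyperplane arrangement in $\C^{2g-1}$. So its cohomology in degree $2g-1$ is pure of weight $2(2g-1)$. By Poincar\'e duality, the target of $\Phi$ is pure of weight zero. It remains to show that $\Phi$ is injective.

Take $\varepsilon$ so small that $\rho^{-1}(N(\varepsilon))\subset\bigcup_\mu N_\mu$. Let $u\in\ker\Phi$, and represent it by a compactly supported closed form $\omega$ on the orbifold $U/\Hg\subset\MM_g$. Write
\[
\rho^*\omega=\sum_\mu\omega_\mu,
\]
where $\omega_\mu$ is supported in $N_\mu$. The compactly supported classes $[\omega_\mu]$ are the components of $\Phi(u)$. They vanish, so $\int_\alpha\omega_\mu=0$ for every $\mu$.

Now let $\nu$ be a non-crossing matching. The integral of $u$ over $\beta_\nu$ is the integral of $\rho^*\omega$ over the set of those $a\in\alpha$ with $\tilde\rho(a)\in U_\varepsilon(V_\nu)$. Every point of $\alpha$ in the support of $\rho^*\omega$ is sent by $\tilde\rho$ into some $U_\varepsilon(V)$. By Lemma~\ref{lem:matching}, this $V$ is $V_\mu$ when the point lies in $N_\mu$. Hence
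\[
\int_{\beta_\nu}u=\sum_{\mu\,:\,V_\mu=V_\nu}\int_\alpha\omega_\mu=0.
\]
Since \eqref{eq:eval} is injective, $u=0$. Therefore $K^{2g-1}=W_0K^{2g-1}=0$.
\end{proof}

\end{document}
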